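\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[lemma]{Example}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}

\begin{document}
\title{Exponential Fermi Acceleration in an Oscillating Mushroom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Gelfreich, Rom-Kedar and Turaev on oscillating mushroom billiards when the cap is fixed and the stem is a long rectangle. For a generic periodic motion of the stem, all but a vanishing fraction of the high-energy orbits outside the permanent island gain energy exponentially for all time, at the predicted rate. Moreover, the logarithm of the energy stays uniformly close, forever, to a random walk with independent steps.
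\end{abstract}
\maketitle

\section{Introduction}
Fermi \cite{Fermi} attributed the energy of cosmic rays to repeated reflections from moving magnetic fields, and Ulam \cite{Ulam} asked whether a ball between periodically moving walls can be accelerated in the same way. In one dimension the answer depends on smoothness. Invariant curves keep the energy bounded if the motion is smooth enough \cite{Pu,LL}, while singularities allow escaping orbits \cite{DD}. We refer to \cite{Dol,GRT12} for surveys.

In two dimensions smooth motion can produce exponential growth. Gelfreich and Turaev \cite{GT} constructed exponentially accelerating orbits from a horseshoe; these orbits form a null set. Shah, Turaev and Rom-Kedar \cite{STR} argued, with numerical support, that such growth becomes typical when the particle is moved between different ergodic components of the frozen billiards (see also \cite{GRST}). The closest rigorous results concern rectangles with moving slits. Zhou \cite{Zhou} proved exponential acceleration of almost every high-energy orbit in the presence of a trapping region. Karagulyan and Zhou \cite{KZ} obtained it for most high-energy orbits without trapping, under strong hyperbolicity. In both papers the components are separated by a physical wall, and the horizontal speed is fixed in resonance with the wall. The orbits considered there thus form a null set in the full phase space.

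In a typical Hamiltonian system the components are expected to be elliptic islands and chaotic seas. Gelfreich, Rom-Kedar and Turaev \cite{GRT} conjectured that repeated capture into an island and release from it also give exponential acceleration (see \cite{Bat,PT} for further evidence). Their model was Bunimovich's mushroom \cite{Bun}. Assuming that the particle stays equidistributed in the chaotic sea and that different periods are independent, they derived a formula for the rate and confirmed it numerically. We know of no proof in the literature.

We study the mushroom
\[
\{x^2+y^2\le1,\ y\ge0\}\cup\{|x|\le w(t),\ -h(t)\le y\le0\},
\]
where $w$ and $h$ are $C^\infty$ and $1$-periodic and $w(0)=\max w<1$ (Figure \ref{fig}). A point particle moves freely and reflects elastically in the frame of the wall. We write $v$ for its speed and $E=v^2/2$ for its energy. The segment between the cap and the stem is called the \emph{mouth}.

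\begin{figure}[ht]
\centering
\begin{tikzpicture}
\draw[thick] (1.6,0) arc (0:180:1.6) -- (-0.8,0) -- (-0.8,-2.2) -- (0.8,-2.2) -- (0.8,0) -- cycle;
\draw[dotted] (-0.8,0)--(0.8,0);
\draw[<->] (0.5,-1.1)--(1.1,-1.1) node[right]{$x=w(t)$};
\draw[<->] (0,-1.9)--(0,-2.5) node[right]{$y=-h(t)$};
\end{tikzpicture}
\caption{The Oscillating Mushroom}\label{fig}
\end{figure}

We prove the conjecture, with its exact rate, for generic motions of a long stem. The dynamics is deterministic, the result holds for infinite time, and it refers to Liouville measure on the full phase space.

\section{Main Results}
We first recall the adiabatic model of \cite{GRT}. At unit speed, the orbits of the frozen table that cross the mouth fill the phase volume
\[
\Omega=\Omega_s+\Omega_c,\qquad \Omega_s=4\pi wh,\qquad \Omega_c=4\pi\int_0^w\sqrt{1-L^2}\,dL .
\]
For $\dot w(s)<0$ let $\hat s=\min\{t>s:w(t)=w(s)\}$. In the model the particle is free at time $0$. A free particle is captured at rate $\lambda$ and changes its energy, according to
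\begin{equation}\label{model}
\lambda=\frac{\max(-\dot\Omega_c,0)}{\Omega},\qquad \frac{d}{dt}\log E=-\frac{\dot\Omega_s}{\Omega}.
\end{equation}
A particle captured at time $s$ keeps its energy until time $\hat s$, when it becomes free again. Let $\xi$ be the change of $\log E$ over $[0,1]$. It is a bounded random variable. If $\mathsf p(s)$ is the probability of being free at time $s$, then
\begin{equation}\label{rate}
\gamma:=\EE\xi=\int_{\{s\in[0,1]:\,\dot w(s)<0\}}\Big(\frac{\Omega(s)}{\Omega(\hat s)}-1-\log\frac{\Omega(s)}{\Omega(\hat s)}\Big)\lambda(s)\mathsf p(s)\,ds .
\end{equation}

A particle that is in the cap at time $0$ with $|x\dot y-y\dot x|\ge w(0)v$ never meets a moving wall. We call the set of these states the \emph{permanent island}.

\begin{thm}\label{thm1}
For every $w_*\in(0,1/2)$ there is $H$ with the following property. Assume that $w_*\le w\le1-w_*$, that $h\ge H$, that the critical points of $w$ are nondegenerate, and that $h(\hat s)\ne h(s)$ for some $s$. Then $\gamma>0$. Among the initial conditions at time $0$ that lie outside the permanent island and have speed in $[V,2V]$, the Liouville proportion of those with
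\begin{equation}\label{growth}
\lim_{t\to\infty}\frac{\log E(t)}{t}=\gamma
\end{equation}
tends to $1$ as $V\to\infty$. In particular, they have infinite measure.
\end{thm}

The last two assumptions hold on an open and dense set of motions. Theorem \ref{thm1} follows from a stronger statement, which says that the model is accurate for all periods at once.

\begin{thm}\label{thm2}
Under the same assumptions there is $\delta_*>0$ such that the following holds for all large $V$. Let the particle leave the stem at a given time $t_0\in[0,V^{-1/2}]$, at the point $(x,0)$ and with velocity $V(\sin\theta,\cos\theta)$, where $(x,\theta)$ has distribution proportional to $\cos\theta\,dx\,d\theta$. On an extension of this probability space there are independent copies $\xi_1,\xi_2,\dots$ of $\xi$ such that, with probability at least $1-V^{-\delta_*}$, \eqref{growth} holds and
\[
\sup_{n\ge1}\Big|\log\frac{E(n)}{E(t_0)}-(\xi_1+\dots+\xi_n)\Big|\le V^{-\delta_*}.
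\]
\end{thm}

\begin{exm}
Let $w(t)=\frac12+\frac14\cos2\pi t$ and $h(t)=h_0+\sin2\pi t$. Then $\hat s=1-s$ for $0<s<1/2$, and both theorems apply for every large $h_0$.
\end{exm}

The main difficulty is that a visit to the cap ends in capture with probability of order $1/v$. This is no larger than the error made by freezing the walls, so ordinary averaging does not see it. We overcome this with a growth lemma that bounds the distribution of the particle at small scales of both phase space and time.

Several ideas are borrowed. Standard pairs and their comparison with a frozen billiard come from Chernov and Dolgopyat \cite{CD} (see also \cite{Gri}), and coupling comes from Young \cite{Young}. Our norm is modeled on the strong stable norm of Demers and Liverani \cite{DL}. The treatment of nearly horizontal orbits resembles that of the stadium \cite{BG}. The resonances of the cap were studied in \cite{AMK,DG}, and capture probabilities were expressed through phase flux in \cite{Nei,GRT}.

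The paper is organized as follows. Section \ref{ScPrel} sets up the return map and the normal form in the stem, and Section \ref{ScCap} treats the cap. The growth lemma is proved in Section \ref{ScGrowth}. Section \ref{ScFrozen} compares the moving and frozen tables, and Section \ref{ScCapture} derives \eqref{model}. Both theorems are proved in Section \ref{ScExp}. Section \ref{ScFinal} lists open problems.

\section{Preliminaries}\label{ScPrel}
Throughout, $V$ is large and speeds are within a bounded factor of $V$. The positive constants $C,c$ depend only on $w_*$, and \emph{not on $h$}. We write $A\asymp B$ for $cB\le A\le CB$. The symbols $O(\cdot)$ and $o(\cdot)$ may depend on the motion. We fix a small absolute constant $\delta$ and put
\[
\kappa=\delta/10,\qquad \epsilon=V^{-1/2-\delta},\qquad \eta=V^{-0.9},\qquad M=\lceil\log^3V\rceil .
\]
We write $V^{s+}$ and $V^{s-}$ for $V^{s+A\delta}$ and $V^{s-A\delta}$, where $A$ is an absolute constant that may change from line to line. We take $\delta$ so small that these corrections are below all numerical gaps between exponents. The distance from $x$ to $\pi\mathbb Z$ is $\|x\|$.

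\subsection{The Return Map}
Let $\mathbf e(\theta)=(\sin\theta,\cos\theta)$ and $\mathbf n(\theta)=(\cos\theta,-\sin\theta)$. A \emph{state} $z=(\theta,L,t,v)$, with $|\theta|\le\pi/2$, is the free motion
\[
\mathbf q(s)=L\mathbf n(\theta)+v(s-t)\mathbf e(\theta).
\]
It crosses $y=0$ at $x=L/\cos\theta$, at time $t+x\sin\theta/v$. Hence it passes through the mouth exactly when it lies in
\[
\cM=\{-w^-\cos\theta<L<w^+\cos\theta\},\qquad\text{where } w^\pm=w(t\pm w^\pm\sin\theta/v).
\]
Here $w^\pm=w(t)+O(1/V)$ in $C^3$.

We unfold the cap to the unit disc. We follow orbits only up to reflections in the coordinate axes, which does not affect the energy. One chord of the disc is sent to the next by
\[
R(\theta,L,t,v)=\big(\theta+\alpha \bmod\pi,\ L,\ t+2\sqrt{1-L^2}/v,\ v\big),\qquad \alpha=\alpha(L)=2\arcsin L .
\]
A particle that leaves the stem in the state $z\in\cM$ re-enters it in the state $R^nz$, where $n\ge1$ is the first return time to $\cM$. The new angle is $\theta+n\alpha-m\pi$ for an integer $m$. The passage through the stem is a map $S:\cM\to\cM$. Let $k$ be its number of side collisions, with the sign of the entrance angle. We call $F=S\circ R^n$ a \emph{step}, and $(n,m)$ and $k$ its \emph{symbols}.

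For constant $w,h$ we obtain the \emph{frozen map} on $(\theta,L)$:
\begin{equation}\label{frozen}
\bar\theta=\theta+n\alpha(L)-m\pi,\qquad \bar L=L+2h\sin\bar\theta-2wk\cos\bar\theta .
\end{equation}
It preserves the probability $\mu=d\theta\,dL/4w$ on $\cM$. The involution $\iota(\theta,L)=(-\theta,L)$ conjugates the frozen $R$ and $S$ to their inverses. The results below also apply to the frozen map. In that case the errors involving $V$ vanish, and the cutoff $\epsilon$ may be any small number.

\subsection{The Normal Form in the Stem}
An entering state is \emph{grazing} if $\cos\theta<\epsilon|\log\epsilon|$, or if both $|\theta|<\epsilon$ and $w-|L|<\epsilon|\log\epsilon|$.

\begin{lemma}\label{stem}
Let $z$ be non-grazing, $\bar z=Sz$, and $\Lambda=2h\cos\theta+2wk\sin\theta$. Then $\Lambda\asymp h/\cos\theta$ and
\begin{align*}
\bar\theta&=\theta+O(1/V),& \bar L&=L+2h\sin\theta-2wk\cos\theta+O(\Lambda/V),\\
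v(\bar t-t)&=\Lambda+O(\Lambda^2/V),& \bar v&=v-2\dot h\cos\theta-2k\dot w\sin\theta+O(\Lambda^2/V).
\end{align*}
In particular $|h\tan\theta-wk|\le1+O(\Lambda^2/V)$ and $\Lambda=2\sqrt{h^2+w^2k^2}+O(1)$.
\end{lemma}
\begin{proof}
The two coordinates move independently. There is one collision with the bottom, at a time $s_0$, and the passage lasts $O(1/(V\cos\theta))=o(1)$. If $|\theta|<\epsilon$, there is no side collision. Otherwise the horizontal speed is large and changes by a factor $1+o(1)$ during the side collisions $s_1,\dots,s_{|k|}$. This gives $\Lambda\asymp h/\cos\theta$.

Flip the relevant axis after each collision. A side collision then subtracts $\pm2[w(s_j)+\dot w(s_j)(s-s_j)]$ from $x(s)$, and the bottom acts on $y(s)$ in the same way. So $\bar{\mathbf q}(s)=\mathbf q(s)-\mathbf a-(s-t)\mathbf b$, where
\begin{align*}
\mathbf b&=2\Big(\pm\sum_{j\ge1}\dot w(s_j),\ \dot h(s_0)\Big),\\
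\mathbf a&=2\Big(\pm\sum_{j\ge1}[w(s_j)+\dot w(s_j)(t-s_j)],\ h(s_0)+\dot h(s_0)(t-s_0)\Big).
\end{align*}
Consequently
\begin{equation}\label{exact}
\bar v\,\mathbf e(\bar\theta)=v\,\mathbf e(\theta)-\mathbf b,\quad
\bar L=(L\mathbf n(\theta)-\mathbf a)\cdot\mathbf n(\bar\theta),\quad
\bar v(\bar t-t)=(\mathbf a-L\mathbf n(\theta))\cdot\mathbf e(\bar\theta).
\end{equation}
Since $s_j-t=O(\Lambda/V)$, we have $\mathbf a=2\big(k(w+O(\Lambda^2/V^2)),\,h+O(\Lambda^2/V^2)\big)$ and $\mathbf b=2(k\dot w,\dot h)+O(\Lambda^2/V)$. Also $\mathbf b\cdot\mathbf n(\theta)=O(1)$. Substitution gives the formulas.
\end{proof}

\subsection{Unstable Curves}
Let $Y=(t,\log v)$. An \emph{outgoing curve} is a graph $L\mapsto(\theta,Y)$ in $\cM$ over an interval, with a measure $\rho\,dL$, such that
\[
|\theta'|,|\theta''|,|\theta'''|\le H^{-1/2},\qquad |(\log\rho)'|\le1,\qquad |Y'|\le v^{-0.95},\qquad |Y''|,|Y'''|\le v^{-0.4}.
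\]
An \emph{incoming curve} is a graph $\theta\mapsto(L,Y)$ in $\cM$, with a measure $\rho\,d\theta$, such that $0\le L'\le1$, $|L''|,|L'''|,|(\log\rho)'|\le C$, and $Y$ obeys $C$ times the bounds above. For a curve $W$ we write $|W|$ for the length of its interval, $\rho_W=\sup\rho$, and $t_W,v_W$ for the values at its midpoint. Along an outgoing curve $\cos\theta$ is constant within a factor $1+CH^{-1/2}$. Such a curve is \emph{full} if both its ends lie on $\partial\cM$; then $|W|\asymp\cos\theta$.

\begin{lemma}\label{curves}
An interval of an outgoing curve with constant symbol $(n,m)$, $n=O(V)$, is mapped by $R^n$ to an incoming curve. A non-grazing incoming curve is mapped by $S$ to outgoing curves, one for each $k$ that occurs, and all but two of them are full. Along the curves the two maps satisfy, respectively,
\begin{equation}\label{tangent}
d\bar\theta=d\theta+n\alpha'dL;\qquad\quad d\bar\theta=(1+O(V^{-0.4}))\,d\theta,\quad d\bar L=dL+(1+O(V^{-0.4}))\Lambda\,d\theta .
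\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from the formula for $R$, since $\theta'+n\alpha'\asymp n$ and $\alpha'\ge2$.

For the second, fix $k$ and let $\partial=\Lambda^{-1}d/d\theta$, with $\Lambda$ held at its value at the point considered. The first collision times solve
\[
v(s_0-t)\cos\theta=h(s_0)+L\sin\theta,\qquad v(s_1-t)\sin\theta=\pm w(s_1)-L\cos\theta .
\]
If $|k|\ge2$, the horizontal speed $U$ is of order $V$. The map from one side collision to the next is then $\mathrm{id}+O(1/V)$ in $C^3$, in the variables $(s,U/V)$. Its first $|k|$ iterates are therefore $\mathrm{id}+O(\Lambda/V)$ in $C^3$. Implicit differentiation gives $\partial^i(s_j-t)=O(\Lambda/V)$ for $i\le3$. The only exception is $|k|=1$, where $\Lambda=O(1)$ and $\partial^i(s_1-t)=O(V^{-1}\epsilon^{-i})$.

Now $\mathbf a-2(kw(t),h(t))$ is a sum of $|k|+1$ terms, each $(s_j-t)^2$ times a smooth function. Since $\Lambda=O(1/\epsilon)$ and $\partial^iY=O(\Lambda^{-i}V^{-0.4})$, we get for $1\le i\le3$
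\[
\partial^i\mathbf a=O(V^{-0.4}),\qquad \Lambda\,\partial^i(\mathbf b/v)=O(V^{-0.49}),\qquad \partial(\mathbf b/v)=O(V^{-0.99}).
\]
By \eqref{exact}, $\Lambda\partial^i(\bar\theta-\theta)=O(V^{-0.49})$, $\partial(\bar Y-Y)=O(V^{-0.99})$ and $\partial^i(\bar Y-Y)=O(V^{-0.49})$. Also $\partial^i\bar L$ is within $O(V^{-0.4})$ of its frozen value. This proves \eqref{tangent}, and shows that $\partial\bar L\asymp1$ and $|\partial^2\bar L|,|\partial^3\bar L|\le C/h$. When $\bar L$ is taken as the parameter, the derivatives of $\bar\theta$ and $\log\bar\rho$ are thus at most $C/h$, and the bounds for $Y$ gain a factor $C/h$. For large $H$ the image is outgoing, with room to spare.

Finally, $k$ changes only where the exit point passes a corner of the mouth. Outgoing curves cross $\partial\cM$ transversally and $\bar L$ increases with $\theta$. So at each such place one image ends at the right corner, $k$ increases by one, and the next image starts at the left corner.
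\end{proof}

\section{The Passage through the Cap}\label{ScCap}
For $z\in\cM$ let $\vartheta_i=\theta+i\alpha-m_i\pi$ be the angle of the chord $R^iz$, and let $w_i$ be the value of $w$ at its time.

\begin{lemma}\label{zeros}
Fix an outgoing curve and a pair $(i,m_i)$ with $1\le i=O(V)$. On the interval where $|\vartheta_i|\le\pi/2$, each of the functions $w^\pm\cos\vartheta_i\mp L$ has at most $C$ zeros. The set where its modulus is below $s$ is covered by $C$ intervals of length $Cs^{1/3}/i$.
\end{lemma}
\begin{proof}
In the variable $u=\vartheta_i$ the function is $CH^{-1/2}$-close in $C^3$ to a member of the compact family $g(u)=w\cos u\mp\sin(ru+\phi)$, $0\le r\le1/2$. Suppose that $g,g',g'',g'''$ vanish at a point. The sums $g+g''$ and $g'+g'''$ give $\sin(ru+\phi)=r\cos(ru+\phi)=0$. Then $\cos u=\sin u=0$, which is impossible. So the interval splits into $C$ parts, on each of which some derivative of order at most three is bounded away from zero. Rolle's theorem and the usual sublevel estimate finish the proof.
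\end{proof}

\subsection{Away from the Edge of the Island}
Let $b_0=V^{-1/3+\delta}$. The \emph{edge layer} is
\[
\cE=\{z\in\cM:\ w(t)-|L|<b_0^2\}.
\]
For $z\notin\cE$ put $\beta_i=\arccos(|L|/w_i)$ and $\beta=\beta_0$, so that $\beta^2\asymp w-|L|$. Let $Q\ge1$ be minimal with $\|Q\alpha\|\le\beta/4$, and write $Q\alpha=p\pi+d$ with $|d|\le\beta/4$. Then $\gcd(Q,p)=1$, and $Q\le4\pi/\beta$ by Dirichlet's theorem. Put
\[
D=\max\big(\epsilon,\ \log V/(V\beta^2)\big),
\]
so that $D=o(\beta)$ and $\eta/\beta=o(D)$. For the frozen map we take $\cE=\emptyset$ and $D=\epsilon$. We call $z$ \emph{resonant} if $|d|<D$ and $\beta-|\theta|<3D$.

\begin{lemma}\label{cap}
Let $z\notin\cE$ be non-resonant. Suppose that $R^nz\in\overline\cM$, $n\ge1$, and $R^iz\notin\cM$ for $0<i<n$. Then:
\begin{enumerate}
\item[(i)] $n\le C/\max(|d|,D)$, and $\beta_i=(1+o(1))\beta$ for $i\le n$.
\item[(ii)] If $i\le n$ and $|\vartheta_i|\le2\beta$, then $|m_iQ-ip|\le C$.
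\item[(iii)] Let $n>Q$ and let $\pm$ be the sign of $d$. Then $|d|\ge D$, $|\beta_0\mp\vartheta_0|\le2|d|$ and $|\beta_n\pm\vartheta_n|\le2|d|$. No chord with $Q<i<n-Q$ lies on $\partial\cM$.
\item[(iv)] $\gcd(n,m_n)\le C$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i\le C/D$ we have $w_i-w_0=O(1/(VD))=o(\beta^2)$. In this range $\beta_i=(1+o(1))\beta$ and
\begin{equation}\label{drift}
\beta_{i+1}-\beta_i=O(1/(V\beta))=o(D/Q).
\end{equation}
Moreover $R^iz\in\cM$ if and only if $|\vartheta_i|<\beta_i+o(D)$.

If $|d|<D$, then $\beta-|\theta|\ge3D$. So $R^Qz\in\cM$ and $n\le Q\le C/D$. If $|d|\ge D$, split the angles into $Q$ progressions with increment $d$. Since $i\alpha=ip\pi/Q+id/Q$, the first $C/|d|$ angles are $|d|$-dense modulo $\pi$. This proves (i). Part (ii) follows from
\begin{equation}\label{lattice}
\pi(m_iQ-ip)=id+Q(\vartheta_0-\vartheta_i).
\end{equation}

If $n>Q$, the chords $Q$ and $n-Q$ miss $\cM$. Their angles are $\vartheta_0+d$ and $\vartheta_n-d$, which gives the inequalities in (iii). If a chord $i$ with $Q<i<n-Q$ were on $\partial\cM$, one of the chords $i\pm Q$ would be in $\cM$.

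For $i=n>Q$ both terms on the right of \eqref{lattice} have the sign of $d$. So $g=\gcd(n,m_n)$ divides a bounded nonzero integer. If $n\le Q$ and $g>1$, the minimality of $Q$ gives $\beta/4<\|n\alpha/g\|\le3\beta/g$.
\end{proof}

Let $\cR$ be the set of pairs $(i,m)$ with $i\ge1$, $\gcd(i,m)\le C$ and $\big||m|\pi/i-\alpha(w)\big|\le C/i^2$. By the spacing of rational numbers,
\begin{equation}\label{sparse}
\cR\text{ has at most $C$ elements in each dyadic range of $i$.}
\end{equation}
With suitable constants, $\cR$ contains $(Q,p)$ for every $z\notin\cE$. It also contains the symbol of a non-resonant $z$ whenever $n\beta$ is below a given constant. For non-resonant $z$, the width $w$ may be evaluated at any time within $O(\eta)$ of the passage.

\subsection{The Edge Layer}
Divide $[0,1]$ into intervals of length $b_0^2$. An interval is \emph{good} if it contains a point $L_*$ at distance at least $V^{-10\delta}$ from the critical values of $w$ such that
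\begin{equation}\label{dioph}
\|i\alpha(L_*)\|\ge V^{-10\delta}/i\qquad(1\le i\le V).
\end{equation}
The other intervals have total length $O(V^{-10\delta}\log V)$. A state in $\cE$ is \emph{good} if $|L|$ lies in a good interval. Let $n_*=V^{1/3+100\delta}$. The \emph{capture set} $\cT$ consists of the good states of $\cE$ with return time greater than $n_*$.

\begin{lemma}\label{edge}
(i) Let $|L|$ be within $V^{-2/3+}$ of a good interval. There are at most $V^{0+}$ integers $1\le i\le n_*$ with $\|i\alpha(L)\|\le V^{-1/3+}$, and they all exceed $V^{1/3-}$.

(ii) If $z\in\cT$, there is $s$ with $w(s)=|L|$, $\dot w(s)<0$ and $|t-s|\le V^{-2/3+}$. The particle re-enters the stem within $V^{-2/3+}$ of $\hat s$, and $\hat s-s\ge V^{0-}$.
\end{lemma}
\begin{proof}
For (i), apply \eqref{dioph} to these integers and their differences.

For (ii), note that $|\dot w|\ge V^{-6\delta}$ whenever $w$ is within $V^{-1/2}$ of $|L|$. By Dirichlet's theorem and \eqref{dioph}, any $V^{1/3}$ consecutive angles are $CV^{-1/3+10\delta}$-dense. Suppose $\dot w(t)>0$. After $n_*/2$ chords the mouth contains all angles $|\vartheta|\le V^{-1/3+46\delta}$, and the particle returns before $n_*$. Hence $\dot w(t)<0$, and after $n_*$ chords $w<|L|-V^{-2/3}$. A return requires $w\ge|L|-O(1/V)$, so none occurs before $\hat s-V^{-1+}$. The argument for $\dot w>0$ gives one within $n_*$ chords after $\hat s$. Between $s$ and $\hat s$ the function $w$ takes a critical value, so $\hat s-s\ge V^{0-}$.
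\end{proof}

\subsection{Evolution of Families}
A \emph{family} $\cG$ is a finite collection of outgoing curves with their measures. We evolve it as follows.
\begin{enumerate}
\item On each curve the set $\{z\notin\cE:\beta-|\theta|<3D\}$ consists of at most two intervals, since $|d\beta/dL|\ge\max(1/2,c/\beta)$. \emph{Discard} such an interval if it contains a resonant point. All its points then satisfy $|Q\alpha-p\pi|\le CD$ for the pair $(Q,p)$ of that point, or have $\beta\le CD$.
\item Discard the states of $\cE$ that are not good, and remove those of $\cT$ as \emph{captured}.
\item Cut what is left into maximal intervals of constant symbol and apply $R^n$. This gives a collection $\cG^{in}$ of incoming curves.
\item Discard the part with $\cos\theta<\epsilon|\log\epsilon|$, and discard the interval $|\theta|<\epsilon$ if it contains a grazing state. Apply $S$ to obtain the family $F\cG$.
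\end{enumerate}

\begin{lemma}\label{pieces}
In (3), a given curve has at most $C$ intervals outside $\cE$ with a given symbol. Its part in $\cE$ is cut into at most $V^{0+}$ intervals.
\end{lemma}
\begin{proof}
Apart from $C$ points, an endpoint of an interval with symbol $(n,m)$ has a chord $1\le i\le n$ on $\partial\cM$. By Lemma \ref{zeros} it suffices to bound the number of possible pairs $(i,m_i)$. Apply Lemma \ref{cap} to the endpoint.

If $n\le Q$, then $|im-nm_i|\le Cn\beta\le C$. By (iv) this leaves $C$ pairs. If $n>Q$, then (ii) and (iv) leave $C$ choices of $(Q,p)$. By (iii), $i\le Q$ or $n-i\le Q$, so (ii) leaves $C$ pairs for each choice. In $\cE$ we use Lemma \ref{edge}(i) instead.
\end{proof}

\section{The Growth Lemma}\label{ScGrowth}
The \emph{flux} of a collection of curves is $Z=\sum\rho_W$. A set that meets each curve in length at most $\ell$ has mass at most $\ell Z$. A \emph{slot} is a time interval $I$ with $\eta\le|I|\le2\eta$. With $a=1-\kappa$, put
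\[
K(\cG)=\sup_{I,\ \sigma\ge\epsilon,\ B}\ \frac1{V|I|\sigma^a}\sum_{t_W\in I,\ W\cap B\ne\emptyset}\rho_W,\qquad
\mathfrak m(\cG)=\sup_I\frac1{V|I|}\sum_{t_W\in I}\operatorname{mass}(W),
\]
where $B$ runs over discs of radius $\sigma$ in the $(\theta,L)$-plane. For the frozen map we omit the slots and the factor $V|I|$, and we also allow $a=\kappa$.

\begin{prop}[Growth Lemma]\label{LY}
If $H$ is large, there are $q=q(w_*)<1$ and a functional $K_*\asymp K$ with the following property. If the speeds in $\cG$ agree within a factor $1+V^{-0.45}$, then
\[
K(\cG^{in})\le CK(\cG),\qquad K_*(F\cG)\le qK_*(\cG)+C\,\mathfrak m(F\cG).
\]
\end{prop}
\begin{proof}
The passages that remain have $n,\Lambda=O(1/\epsilon)$, and $(n,m)$ determines $L$ within $C/n$. So the symbol and the final slot of a passage determine its duration within $o(\eta)$. For each symbol, the curves arriving in $I$ therefore started in one time interval of length $(1+o(1))|I|$. With this understood we suppress the slots and the factor $V|I|$. Write $K=K(\cG)$ and fix a disc $B$ of radius $\sigma$.

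\emph{Step 1: the cap.} Suppose the points with symbol $(n,m)$ that land in $B$ start outside $\cE$ in a set of diameter $r\ge c\epsilon$. By Lemma \ref{pieces} they contribute at most $CKr^a/n$ to the flux of $\cG^{in}$ through $B$. We may always take $r=Cn\sigma$. By \eqref{sparse}, the points with $n\le C_1/\beta$ thus contribute $CK\sigma^a$. The large constant $C_1$ is fixed below.

Sort the other points outside $\cE$ into classes according to $(Q,p)$, the sign of $d$, the bounded integer $mQ-np$, and the dyadic number $D_*$ with $D_*\le|d|<2D_*$. Within a class, $n$ is fixed modulo $Q$ and determines $m$. Also $L$ varies by at most $C\ell$, where $\ell=\min(\sigma,D_*/Q)$. By \eqref{lattice} and Lemma \ref{cap}(iii), the quantity $n|d|/Q+\beta_0+\beta_n$ is constant on the class up to $CD_*$.

Compare two points of the class, with $n_1\ge n_2$. Their final times differ by $O(\eta)$. By \eqref{drift} and $n_2\beta>C_1$, their values of $\beta_0$, and of $\beta_n$, differ by at most
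\[
Cn_2|L_1-L_2|/C_1+o\big(D_*+(n_1-n_2)D_*/Q\big).
\]
Therefore
\[
\Big|(1+o(1))(n_1-n_2)\frac{|d_1|}Q+n_2\frac{|d_1|-|d_2|}Q\Big|\le CD_*+\frac{Cn_2}{C_1}|L_1-L_2| .
\]
Here $|d_1-d_2|/Q\asymp|L_1-L_2|$. It follows that $n_1-n_2\le CQ(1+n_2\ell/D_*)\le Cn_2$. So if $n_0$ is the least return time in the class, the class has at most $C(1+n_0\ell/D_*)$ symbols. If $n_1=n_2$ and $C_1$ is large, it also follows that $n_2|L_1-L_2|\le CD_*$. By Lemma \ref{cap}(iii), the starting points with a given symbol then have diameter at most $C\min(n_0\sigma,D_*)$. Since $n_0>Q$, the class contributes at most
\[
CK\Big(\frac1{n_0}+\frac\ell{D_*}\Big)\min(n_0\sigma,D_*)^a\le\frac{CK}Q\min(Q\sigma,D_*)^a .
\]
Across $B$ the number $d$ varies by $CQ\sigma$, so only $C$ values $D_*\ge Q\sigma$ occur. The sum over $D_*$ is at most $CKQ^{a-1}\sigma^a$. By \eqref{sparse}, the sum over $(Q,p)$ is at most $CK\sigma^a$.

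Finally, by Lemma \ref{edge}(i) the edge layer contributes at most $V^{-1/3+}Kb_0^a\le K\epsilon^a$. This proves $K(\cG^{in})\le CK$.

\emph{Step 2: nearly horizontal orbits.} A long stem gives no gain for these orbits, so we need the exact constant. Let $u=\operatorname{sgn}(\theta)\cos\theta$. For a small $\nu$, let $A=A(\cG)$ be the least number such that, for all $r\ge\epsilon$ and both signs, the curves with midpoint in $\{r\le\pm u\le(1+\nu)r\}$ have flux at most $A\nu r^a$. Then $A\le CK/\nu$.

For small $u$ the chords satisfy $u_i\approx u-2iL$, and the mouth is approximately $|L|<w|u|$. Define
\[
\chi(u,\bar u)=\sum_{n\ge1}\frac1{4nw}\mathbf 1\Big[|L|<w\min(|u|,|\bar u|),\ \ |L|\ge w|u-2iL|\text{ for }0<i<n\Big]_{L=(u-\bar u)/2n}.
\]
Only $n\le C$ and $|u|\asymp|\bar u|$ occur. The kernel is bounded, symmetric, and depends only on $u/\bar u$. For fixed $\bar u$, almost every $L$ with $|L|<w|\bar u|$ corresponds to exactly one pair $(n,u)$. Hence $\int\chi(u,1)\,du=1$. By symmetry $\int\chi(u,1)u^{-2}du=1$ too. Since $0<1-a<2$ and $\chi\le C$, the strict Jensen inequality gives
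\[
\int\chi(u,1)|u|^{a-1}du\le q_0=q_0(w_*)<1 .
\]

Fix $q_0<q_1<q_2<1$. Let $\Psi_k$ be the flux of the curves of $\cG^{in}$ that have undiscarded points with stem symbol $k$, and let $\bar u$ be the value of $u$ at one such point. Suppose $|\bar u|\le c_0$. Since $|\bar u|\ge\epsilon|\log\epsilon|$, nothing was discarded by rule (1) from the parents of these curves. The inequalities defining $\chi$ are linear in $u/\bar u$ and are strict at $u/\bar u=1$, uniformly in $w$. So they switch transversally, at no more than $C$ values of $u/\bar u$. Outside a small neighborhood of these values, a parent yields one such curve with return time $n$ if the indicator equals $1$, and none otherwise. Inside it, a parent yields at most $C$. The density is divided by nearly $2n$. Thus, if $\nu$, $c_0$ and $1/H$ are small, a Riemann sum gives
\begin{equation}\label{tip}
\Psi_k\le2wq_1A|\bar u|^a .
\end{equation}
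The range $r\le\pm u\le(1+\nu)r$ contains $\nu h/(wr)$ values of $k$, and the stem divides densities by $2h/r$, both up to factors close to $1$. So the ranges with $r\le c_0/2$ contribute at most $q_2A$ to $A(F\cG)$.

\emph{Step 3: the stem.} Let $Z_1$ be the flux of the curves of $F\cG$ with $\cos\theta\ge c_0/4$. Separating the full curves from the others, Lemma \ref{curves} gives
\[
Z_1\le CK/h+C\mathfrak m(F\cG),\qquad A(F\cG)\le q_2A+CZ_1 .
\]
From now on $C$ may depend on $\nu$ and $c_0$.

Consider the curves of $F\cG$ that meet $B$ where $\cos\theta\asymp r$, with $r$ dyadic. By Lemma \ref{stem} they involve at most $C(1+h\min(\sigma,r)/r^2)$ values of $k$. If $h\sigma\le r^2$, each $k$ has its preimage in a disc of radius $C\Lambda\sigma$. These ranges contribute $\sum_rCK\Lambda^{a-1}\sigma^a\le CKh^{a-1}\sigma^a$.

Every other range contributes at most $Cr^{-1}\min(\sigma,r)\max\Psi_k$. For $r\le c_0/2$ these terms add up to $CA\sigma^a$, by \eqref{tip}. For larger $r$ they add up to $CK\sigma$, and the flux of these curves is also at most $Z_1$. For any $\sigma_0>0$ we conclude that
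\[
K(F\cG)\le C(h^{a-1}+\sigma_0^{1-a})K+CA+\sigma_0^{-a}Z_1 .
\]
Put $K_*=K+C_2A$. Choose $C_2$ large, then $\sigma_0$ small, and then $H$ large.
\end{proof}

For the frozen map, iteration gives
\begin{equation}\label{frozenK}
K(F^j\cG)\le Cq^jK(\cG)+C\operatorname{mass}(\cG),\qquad Z(F^j\cG)\le Cq^j\epsilon^{-\kappa}Z(\cG)+C\operatorname{mass}(\cG).
\end{equation}
The second inequality is the first one with $a=\kappa$.

For the moving table, call an outgoing curve $W$ \emph{admissible} if $|W|\ge v_W^{-0.17}$. Take an admissible curve $W_0$ of unit mass with $|t_{W_0}|\le1$, and put $V=v_{W_0}$. The \emph{run} from $W_0$ is the sequence $\cG_j=F^jW_0$, with one stopping rule: once a curve has $t_W>2$ or $|\log(v_W/V)|>1+3\max|\dot\Omega_s/\Omega|$, we follow it for only $M$ more steps. A run has $O(V)$ steps. We write $\PP$ and $\EE$ for the measure on $W_0$ and its expectation, and $z_j=(\theta_j,L_j,t_j,v_j)$ for the state after $j$ steps.

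\begin{cor}\label{runK}
The collections $\cG_*=\bigcup_{j\ge M}\cG_j$ and $\cG_*^{in}$ have $K=O(1)$ and $Z=O(V)$.
\end{cor}
\begin{proof}
Divide the $(t,\log v)$-plane into squares $\square$ of side $V^{-0.46}$. Let $\cG_\square$ collect the curves of all the $\cG_j$ with midpoint in $\square$. Along an orbit $\log v$ is Lipschitz in $t$, and $M$ steps last $o(V^{-0.46})$. So Proposition \ref{LY} applies $M$ times to $\cG_\square$. An orbit makes $O(V\eta)$ steps in a slot, hence
\[
K(F^M\cG_\square)\le Vq^MZ(\cG_\square)+O\big(\PP(\text{the orbit visits }\cG_\square)\big).
\]
Only squares within time $2V^{-0.46}$ of a slot contribute to it, and an orbit visits $O(1)$ of them. So $K(\cG_*)\le Vq^M\sum_jZ(\cG_j)+O(1)$, and the same bound holds for $\cG_*^{in}$ up to a constant. On the other hand, Proposition \ref{LY} for the first $M$ steps gives $\sum_jZ(\cG_j)\le V^3+O(V)K(\cG_*)$. All these quantities are finite and $q^M\le V^{-10}$, so the claim follows.
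\end{proof}

\section{Comparison with the Frozen Map}\label{ScFrozen}
\subsection{Tame Steps}
Let $N$ be large. A step is \emph{$N$-tame} if
\[
\|i\alpha\|\ge N^{-1}\ \text{ for }1\le i\le\beta^{-1}\log N,\qquad \big||L|-w_i\cos\vartheta_i\big|\ge N^{-3}\ \text{ for }0\le i\le n .
\]
Put $N_0=V^{1/5}$; \emph{tame} will mean $N_0$-tame. For the moving table we use only $N=O(N_0)$. An $N$-tame step has $\beta\ge c\log N/N$, $|L|\ge c/N$, $n\le CN$ and $\Lambda=O(N)$. It is neither discarded nor captured, provided $\epsilon N$ is small. Tameness is stable: if $L$, the $\vartheta_i$ and the $w_i$ change by at most $cN^{-3}$, the passage keeps its symbol and is $2N$-tame.

\begin{lemma}\label{wild}
(i) On an outgoing curve, the points whose step is not $N$-tame are covered by $N\log^CN$ intervals of total length $N^{-1}\log^CN$.

(ii) Suppose that $N\asymp N_0$, that $w$ is within $V^{-1/3}$ of a good interval, and that $w-|L|\le V^{-1/3+}$ on the curve. Then $V^{1/30+}$ intervals of total length $V^{-11/30+}$ suffice. The sum of $1/n$ over the symbols of $N$-tame points is at most $V^{-1/6+}$.
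\end{lemma}
\begin{proof}
Since $N/V=o(N^{-3})$, stability reduces the proof to the frozen map. Exclude the two intervals where $\beta\le\log N/N$; they have length at most $CN^{-2}\log^2N$. Elsewhere, a reduced fraction $m/i$ violating the first condition satisfies $i\le N$ and $||m|\pi/i-\alpha(w)|\le Ci^{-2}\log^2N$. There are $C\log^3N$ such fractions, and each excludes an interval of length at most $1/(Ni)$.

Lemma \ref{cap} applies to the remaining points. If the chord $i\ge1$ violates the second condition, or if $i=n$, then $|\vartheta_i|\le2\beta$. So $i\le CN$ and $|m_iQ-ip|\le C$ for some $(Q,p)\in\cR$ with $Q\le N$. For given $(Q,p)$, these $i$ lie in $C$ residue classes modulo $Q$. By Lemma \ref{zeros} each pair $(i,m_i)$ excludes $C$ intervals of length $C/(Ni)$. The chord $i=0$ excludes two intervals of length $CN^{-3}$. Summing with \eqref{sparse} gives (i).

In case (ii), $\beta\le V^{-1/6+}$. So every $i\ge1$ above has $\|i\alpha\|\le V^{-1/6+}$, and the same holds for $Q$. If $i\le V^{1/6}$, then also $\|i\alpha(L_*)\|\le V^{-1/6+}$. By \eqref{dioph}, all these $i$ and $Q$ are at least $V^{1/6-}$. The same sums now give (ii).
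\end{proof}

Take a frozen curve $W$ of unit mass and the cutoff $\epsilon=1/N$. Each step discards length at most $C\epsilon|\log\epsilon|$ from each curve. So \eqref{frozenK} and Lemma \ref{wild} give
\begin{equation}\label{tameprob}
\PP(\text{step $j$ is not $N$-tame})\le C(j+1)N^{-1+2\kappa}/|W| .
\end{equation}

\subsection{Shadowing}
Freeze the table at a time $t_*$ and put $e=V^{-0.79}$. Consider an orbit of the moving table that starts within $2\eta$ of $t_*$ and makes $O(M)$ non-grazing steps with $n,\Lambda=O(N_0)$. By Lemma \ref{stem} it satisfies \eqref{frozen} with errors $o(e)$. In the next lemma the curve $W$ may belong to either table. If the moving table is involved, we assume $l=O(M)$, $N_j=O(N_0)$, and starting times within $2\eta$ of $t_*$. Otherwise we may take $e=0$.

\begin{lemma}\label{shadow}
Let $(\theta_j,L_j)_{0\le j\le l}$ satisfy \eqref{frozen}, for given symbols, with errors $o(e)$. Put $r_j=2^{-j}r+e$. Assume that for $j<l$ the frozen step from $(\theta_j,L_j)$ has the given $(n,m)$ and is $N_j$-tame, with $N_j^{-3}\ge Cr_j$. Assume that $w\cos\theta_l-|L_l|\ge Cr_l$. Let $W$ be an outgoing curve that is defined over $|L-L_0|\le2r_0$ and has $|\theta-\theta_0|\le r_0$ there.

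Then $W$ contains exactly one point whose orbit has these symbols and ends with $L=L_l$. After $j$ steps this orbit is within $Cr_j$ of the given one, and so are its chords. If the given sequence is an orbit from a curve $\widetilde W$, the two values of $\log(dL_l/dL_0)$ differ by at most $C(r+s)+O(lV^{-0.4})$, where $s$ is the difference of the initial slopes.
\end{lemma}
\begin{proof}
Suppose the $j$-th image of $W$ has a piece $W_j$ over $|L-L_j|\le2r_j$ with $|\theta-\theta_j|\le r_j$. Since $n\alpha'\ge2$, the angle $\vartheta_n$ sweeps the interval $|\vartheta_n-\theta_{j+1}|\le2r_j$. On that part all chords are within $Cr_j$ of the given ones, so the symbol $(n,m)$ is the same. The stem formula with the given $k$ expands by $\Lambda\ge h$. So the image covers $|L-L_{j+1}|\le2r_{j+1}$, and there $|\theta-\theta_{j+1}|\le Cr_j/h+o(e)\le r_{j+1}$. These points lie in the mouth with a margin, so by Lemma \ref{stem} their true stem symbol is $k$. This constructs $W_{j+1}$, and existence follows.

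The differences of two orbits with the same symbols satisfy
\begin{equation}\label{diff}
\Delta\theta_{j+1}=\Delta\theta_j+A_j\Delta L_j+o(e),\qquad \Delta L_{j+1}=\Delta L_j+B_j\Delta\theta_{j+1}+o(e),
\end{equation}
with $A_j\ge2$ and $B_j\ge h$. Suppose both start on $W$ and $\Delta L_l=0$. Then $\max|\Delta L_j|\le\max|\Delta\theta_j|+o(e)$ and $\max|\Delta\theta_j|\le\frac12\max|\Delta L_j|+o(e)$. So all differences are $o(e)$. Both orbits therefore stay on the pieces $W_j$, and they coincide.

By \eqref{tangent}, a slope $u$ becomes $1/(\Lambda+1/(u+n\alpha'))$, and the expansion is $1+\Lambda(u+n\alpha')$, both with relative error $O(V^{-0.4})$. The first expression contracts in $u$. It and the logarithm of the second are $C$-Lipschitz in $(u,L_j,\theta_{j+1})$. Summing over $j$ gives the last claim.
\end{proof}

\subsection{Equidistribution}
\begin{lemma}\label{mix}
Freeze the table at any time. Let $W$ be an outgoing curve of unit mass with $|W|\ge V^{-10}$. For every Lipschitz $g$,
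\[
|\EE_W(g\circ F^M)-\mu(g)|\le V^{-10}\|g\|_{\rm Lip}.
\]
\end{lemma}
\begin{proof}
Assume $\|g\|_{\rm Lip}=1$, where the norm includes the supremum. Let $\ell=V^{-100}$. Let $\operatorname{osc}(l)$ be the oscillation of $\EE_W(g\circ F^l)$ over curves of unit mass and length at least $\ell$. Use the cutoff $\epsilon=\ell^3$, and let $l_0$ be an integer close to a large multiple of $\log V$. By \eqref{frozenK}, the images of such a curve have $Z\le C$ from step $l_0-1$ on. The mass discarded in $3l_0$ steps is at most $\ell$.

After $l_0$ steps the curves that are not full have mass at most $C/h$, and those with $\cos\theta<c_1$ have mass at most $Cc_1$. So half of the mass lies on full curves with $\cos\theta\ge c_1$. On such a curve the points with $|L|\le c_2$ have symbol $(1,0)$, and their new angles cover $[\theta-c_2,\theta+c_2]$. After the stem there is a full curve of relative mass at least $c/h$ within $C/h$ of each of these angles. Hence, after a fixed number of further steps, a mass $p_0>0$, independent of $V$, lies on full curves with $|\theta|\le C/H$. Given two initial curves, we pair these portions, splitting masses as needed.

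Let $W,\widetilde W$ be such a pair, normalized. Take $r=C/H$ and $N_j=(2^{-j}r)^{-1/4}$. By \eqref{tameprob}, step $j$ is $N_j$-tame for all $j$, except on a subset of $W$ of mass
\begin{equation}\label{alltame}
Cr^{1/8}/|W|.
\end{equation}
This is below $1/2$ for large $H$. By Lemma \ref{shadow}, at least a third of the mass of $F^{l_0}W$ lies on subcurves $U$ with the following property. A subcurve $\widetilde U$ of $F^{l_0}\widetilde W$ has the same symbols, the same interval, and a density within a factor $C$. Solving \eqref{diff} backwards from $\Delta L_{l_0}=0$ gives $|\Delta\theta_j|\ge h|\Delta\theta_{j+1}|$. So $U$ and $\widetilde U$ are within $\pi h^{-l_0}\le\ell^{100}$ of each other.

Remove from both the density $c\rho$, where $\rho$ is the density on $U$. The remaining densities are piecewise log-Lipschitz, with bounded constants and bounded flux. Cut all curves into pieces of length between $\ell$ and $2\ell$, drop the shorter ones, and replace densities by constants. This changes the measures by $C\ell$ in total variation.

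For a matched pair of pieces, apply Lemma \ref{shadow} and \eqref{alltame} again, now with $r=C\ell^{100}$. The slopes differ by at most $C\ell$, so the two means of $g\circ F^l$ differ by at most $C\ell$ for every $l$. The unmatched pieces are controlled by $\operatorname{osc}(l)$. Thus
\[
\operatorname{osc}(l+2l_0+C)\le(1-cp_0)\operatorname{osc}(l)+C\ell,
\]
and $\operatorname{osc}(M)\le V^{-20}$. Finally $\mu$ is invariant and, up to mass $C\ell$, is an average of segments $\theta=\mathrm{const}$ of length at least $\ell$.
\end{proof}

\begin{cor}\label{equi}
Let $W$ be an outgoing curve of unit mass for the moving table, with $|W|\ge V^{-1/5}$. The first $2M$ steps are tame outside a set of mass $V^{-1/5+}/|W|$. With $\mu$ frozen at $t_W$,
\[
|\EE_Wg(\theta_M,L_M)-\mu(g)|\le\|g\|_\infty V^{-1/5+}/|W|+V^{-3/4}\|g\|_{\rm Lip}.
\]
\end{cor}
\begin{proof}
Project $W$ to the frozen mouth. By \eqref{tameprob}, outside a set of the stated mass the frozen orbit is $N_0/2$-tame for $2M+1$ steps and starts at distance at least $Ce$ from the ends. Lemma \ref{shadow} maps these points injectively to tame orbits from $W$, and distorts mass by a factor $1+O(V^{-1/3})$. Now use Lemma \ref{mix}.
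\end{proof}

\section{Capture and Release}\label{ScCapture}
In this section we study one run. By Corollary \ref{equi}, its first $2M$ steps are tame with probability at least $1-V^{-0.03+}$. For later steps we use the following consequence of Corollary \ref{runK}. Suppose a set lies in a disc of radius $\sigma\ge\epsilon$ and meets each curve in length at most $\ell$. Then the expected number of visits to it during a slot, at steps $j\ge M$, is
\begin{equation}\label{visits}
O(V^{1+\kappa}\eta\,\sigma\ell).
\end{equation}

\subsection{Discarded Orbits}
\begin{lemma}\label{loss}
The discarded mass is $O(V^{-\delta})$. Moreover, $\tau_j=v_j(t_{j+1}-t_j)$ satisfies $\EE\sum_{j\ge M}\tau_j^2\le V^{1+}$, where the sum is over the completed steps of the run.
\end{lemma}
\begin{proof}
Since the critical points of $w$ are nondegenerate, every $f\ge0$ satisfies
\begin{equation}\label{morse}
\int_0^1f(w(t))\,dt=O\big((\|f\|_\infty\|f\|_{L^1})^{1/2}\big).
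\end{equation}
By \eqref{visits}, grazing costs $O(V^{1+\kappa}\epsilon^2\log^2V)$. By \eqref{visits} and \eqref{morse}, the states of $\cE$ that are not good cost $O(V^{1+\kappa}b_0^3V^{-5\delta}\log V)$. Both are $O(V^{-\delta})$.

Next fix a slot, a dyadic $b$, a pair $(Q,p)\in\cR$ with $Q\le C/b$, and $D'\ge\epsilon$. Consider the states outside $\cE$ with
\begin{equation}\label{wedge}
\beta\asymp b,\qquad |Q\alpha-p\pi|\le D',\qquad \beta-|\theta|\le D'.
\end{equation}
Let $\ell\le C\min(b^2,D')$ be the length of $\{L:|w-|L||\le Cb^2,\ |Q\alpha-p\pi|\le D'\}$. The set \eqref{wedge} lies in $C$ discs of radius $C(D'+\ell/b)$, and meets each curve in length at most $C\min(\ell,bD')$. So it receives $O(V^{1+\kappa}\eta\,\ell D')$ visits. There are $O(\log^2V)$ choices of $b$ and $(Q,p)$.

Rule (1) corresponds to $D'=CD$. Where $D=\epsilon$, the cost is again $O(V^{1+\kappa}\epsilon^2\log^2V)$. Where $D\asymp\log V/(Vb^2)$, consider $f(w)=\sum_{(Q,p)}\ell/b^2$. Then $f\le C\log V$ and
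\[
\int f\,dw\le C\sum_{Q\le C/b}D\le CD/b\le CV^{-3\delta}\log V .
\]
By \eqref{morse} the cost is $O(V^{\kappa-3\delta/2}\log^CV)=O(V^{-\delta})$.

Completed steps have $\tau_j=O(1/\epsilon)$. Let $P=O(1/\epsilon)$. By Lemma \ref{cap}, a step outside $\cE$ with $n>P$ satisfies \eqref{wedge} with $D'=O(1/P)$. A step with $\Lambda>P$ enters the stem with $\cos\theta=O(1/P)$. So the expected number of such steps is at most $V^{1+}P^{-2}$. The expected number of steps in $\cE$ is $V^{0+}$, and they have $\tau_j=O(n_*)$. Summing over dyadic $P$ gives the second claim.
\end{proof}

By the Cauchy--Schwarz inequality, for any random set of completed steps $j\ge M$,
\begin{equation}\label{CS}
\text{an expected number at most $V^{1-s}$ implies } \EE\sum\tau_j\le V^{1-s/2+}\text{ over that set.}
\end{equation}
The same covering argument, applied to $\mu$, gives $\mu(\tau>P)=O(P^{-2}\log^CP)$ for the frozen map.

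\subsection{Averaging}
Let $X_j$ be either $\tau_j$ or $\Upsilon_j=v_j\log(v_{j+1}/v_j)$. Note that $\Upsilon_j=O(\tau_j)$. Their frozen versions are $\tau=2n\sqrt{1-L^2}+\Lambda$ and $\Upsilon=-2\dot h\cos\bar\theta-2k\dot w\sin\bar\theta$. At a given entrance angle the mean of $k$ is $h\tan\bar\theta/w$. This and Kac's formula for the rotation give the $\mu$-means
\[
\langle\tau\rangle=\Omega/4w,\qquad \langle\Upsilon\rangle=-\dot\Omega_s/8w .
\]

\begin{lemma}\label{avg}
Let $|\omega|\le1$, with Lipschitz constant $V^{0.7}$ in $(t,\log v)$. Then, summing over completed steps,
\[
\EE\max_J\Big|\sum_{M\le j<J}\omega(t_j,v_j)\big(X_j-\langle X\rangle(t_j)\big)\Big|\le V^{0.99+}.
\]
\end{lemma}
\begin{proof}
Let $N_1=V^{0.02}$ and freeze the table at time $t$. Multiply the frozen $X$ by a cutoff that equals $1$ where two successive steps are $N_1$-tame, and vanishes at distance $N_1^{-6}$ from that set. The product $g_t$ is $O(N_1)$ and has Lipschitz constant $O(N_1^7)$. By Lemma \ref{wild} and the tail bound for $\mu$, we have $|\mu(g_t)-\langle X\rangle(t)|\le V^{-0.01+}$.

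Let $W\in\cG_j$ contain $z_j$, and put
\[
G_j=\omega(t_W,v_W)\big(g_{t_W}(\theta_{j+M},L_{j+M})-\mu(g_{t_W})\big),
\]
with $G_j=0$ if the orbit leaves the run earlier. If the steps from $j$ to $j+M-1$ are tame and the next two are $N_1/2$-tame, then $G_j$ is within $V^{-0.01+}$ of the term $j+M$ of our sum. By Corollary \ref{runK} and Lemma \ref{wild}, the expected number of other indices is at most $V^{0.98+}$. We have $g_{t_W}=O(\tau_{j+M})$ whenever the first $M$ of these steps are tame, which fails for only $V^{0.8+}$ indices on average. So by \eqref{CS} the other indices contribute $V^{0.99+}$ to either sum.

Let $\mathcal F_j$ be generated by the pieces of $W_0$ that correspond to the curves of $\cG_j$, and by all Borel subsets of the rest of $W_0$. If $|W|\ge V^{-0.1}$ and the stopping rule has not been triggered, Corollary \ref{equi} gives $|\EE(G_j|\mathcal F_j)|\le V^{-0.08+}$. The expected number of remaining indices is $O(V^{0.9})$. By expansion, $G_j$ is $\mathcal F_{j+2M}$-measurable up to an error $V^{-10}$. Subtract the conditional means and split the indices into residue classes modulo $2M$. Each class gives a martingale with increments $O(N_1)$. By Doob's inequality these contribute $O(MN_1\sqrt V)$.
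\end{proof}

Apply the lemma to $\Upsilon$ with $\omega$ proportional to $V/v$, and to $\tau$ with $\omega$ proportional to $V\langle\Upsilon\rangle/(v\langle\tau\rangle)$. With probability $1-O(V^{-\delta})$ we obtain, throughout the run,
\begin{equation}\label{adiabatic}
2\log\frac{v_j}{v_0}=-\int_{t_0}^{t_j}\frac{\dot\Omega_s}{\Omega}\,dt+O(V^{-\delta}).
\end{equation}
On this event the stopping rule is not triggered by the speed.

\subsection{The Approach to the Edge}
The next lemma shows that the failures of shadowing do not concentrate on the small set where capture occurs.

\begin{lemma}\label{back}
The expected number of $j\ge2M$ for which $z_j$ is a good state of $\cE$ and one of the preceding $M$ steps is not tame is at most $V^{-1/30+}$.
\end{lemma}
\begin{proof}
Let $y$ be the state at the entrance to the stem in the last step that is not tame. Then $Sy$ reaches $z=z_j$ in $l<M$ tame steps. Fix $l$ and the slot $I$ of the incoming curve of $y$, and freeze the table at a time in $I$. The frozen $w$ is within $Cb_0^2$ of a good interval.

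Let $\Gamma$ consist of the two incoming curves $L=\pm(w-V^{-0.65})$, $|\theta|\le V^{-1/3+2\delta}$, with density $1$. The reversed orbit from $\iota z$ to $\iota y$ satisfies the frozen equations up to $o(e)$, and starts within $2V^{-0.65}$ of $\Gamma$. The induction in Lemma \ref{shadow}, begun at a stem passage, shadows it by a frozen orbit from $\Gamma$. This orbit ends at a point $y^*$ within $O(V^{-0.65})$ of $\iota y$.

The last stem passage may have no margin. There we use the frozen formula with the prescribed $k$, and keep its image up to distance $O(V^{-0.65})$ outside the mouth. This adds at most two curves for each incoming curve. Let $\mathcal U_l$ be the resulting collection of curves that can contain $y^*$.

Clearly $Z(\mathcal U_0)=O(1)$. The curves of $\mathcal U_0$ satisfy $w-|L|\le V^{-1/3+}$, so Lemma \ref{wild}(ii) applies to them. With Lemma \ref{pieces} and \eqref{frozenK}, it gives $Z(\mathcal U_l)\le V^{-1/6+}$ for $l\ge1$.

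The frozen step from $y^*$ is not $N_0/2$-tame. Otherwise, by stability, the passage ending at $y$ would be tame. So $y^*$ lies outside the mouth or in the intervals of Lemma \ref{wild}. For each $U\in\mathcal U_l$, the corresponding states $y$ thus lie in discs of radii $\sigma_i\ge\epsilon$ with
\[
\sum\sigma_i\le V^{-11/30+}\quad(l=0),\qquad \sum\sigma_i\le V^{-1/5+}\quad(l\ge1).
\]

By \eqref{tangent}, the derivative from $y$ to $z$ is, up to a factor $1+o(1)$ in each entry, an alternating product of the matrices $\left(\begin{smallmatrix}1&0\\ \Lambda&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&n\alpha'\\0&1\end{smallmatrix}\right)$. It begins and ends with a matrix of the first kind. The expansion of any incoming curve is comparable to its lower left entry. This entry is unchanged when the order of the factors is reversed. Hence $dL(z)/d\theta(y)\asymp1/\rho_U$.

For given symbols, $L(z)$ is injective on an incoming curve, and it ranges over a set of length $Cb_0^2$. So the states $y$ corresponding to $U$ meet each curve in length at most $Cb_0^2\rho_U$. By \eqref{visits}, and since $1/5+1/6=11/30$, the total over $U$, $l$ and $I$ is at most $V^{1+}b_0^2V^{-11/30}=V^{-1/30+}$.
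\end{proof}

We also need a frozen version. Partition time into slots. For each slot $I$, project the curves of $\cG_*$ with $t_W\in I$ to the mouth of the table frozen in $I$. Evolve them for $M$ steps by that frozen map, with $\epsilon=V^{-1/2-\delta}$. By \eqref{frozenK} each image has $K=O(V\eta)$, so \eqref{visits} holds at each step. The proof of Lemma \ref{loss} shows that the mass discarded, summed over all slots, is $O(V^{-\delta})$. The proof of Lemma \ref{back} applies as well, with $N_0/2$ in place of $N_0$ and with the good part of $\cE$ enlarged by $b_0^2$.

\subsection{The Capture Rate}
Let $\zeta$ be the time $t_j$ at which the orbit is captured, with $\zeta=\infty$ if it is not.

\begin{prop}\label{poisson}
Uniformly for $t_{W_0}\le u\le3/2$,
\[
\PP(\zeta>u)=\exp\Big(-\int_{t_{W_0}}^u\lambda\,dt\Big)+O(V^{-\delta/2}).
\]
\end{prop}
\begin{proof}
\emph{Step 1: smoothing.} Let $r_*=V^{-0.7}$, and use the distance
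\[
\max\big(|\Delta\theta|,\,|\Delta L|,\,|\Delta t|,\,V^{-1/2}|\Delta\log v|\big).
\]
Let $g^+$ take values in $[0,1]$, have Lipschitz constant $1/r_*$, equal $1$ within $r_*$ of $\cT$, and vanish beyond $2r_*$. Define $1-g^-$ in the same way for the complement of $\cT$. Put $p^\pm(t,v)=(4w(t))^{-1}\iint g^\pm\,d\theta\,dL$. We claim that
\begin{equation}\label{ppm}
p^+\le V^{-1+},\qquad p^+-p^-\le V^{-1-1/30+}.
\end{equation}

The first bound is the area of the edge layer. For the second, fix $(t,v)$. By Lemma \ref{edge}(i), membership in $\cT$ nearby is decided by $C$ inequalities on $L$ and by the mouth inequalities for $V^{0+}$ chords $0\le i\le n_*$. These chords have $|\vartheta_i|\le V^{-1/3+}$. A displacement by $2r_*$ changes $w^\pm\cos\vartheta_i\mp L$ by at most $r_*V^{0+}$, because $n_*|\vartheta_i|\le V^{0+}$. Since $(\theta,L)\mapsto(\vartheta_i,L)$ preserves area, each inequality is in doubt on an area of at most $r_*V^{-1/3+}$. This proves \eqref{ppm}.

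\emph{Step 2: comparison.} We show that, up to errors $O(V^{-\delta})$,
\begin{equation}\label{sandwich}
\EE\sum_{j\ge M,\ t_j\le u-2e}p^-(t_j,v_j)\ \le\ \PP(\zeta\le u)\ \le\ \EE\sum_{j\ge M,\ t_j\le u+2e}p^+(t_j,v_j).
\end{equation}

For the upper bound we may ignore three kinds of capture. The first occurs before step $2M$. The second is covered by Lemma \ref{back}. The third has $w\cos\theta-|L|\le r_*$, and costs $V^{1+}b_0r_*=V^{-1/30+}$ by \eqref{visits}. Every other capture comes from a curve $W\in\cG_*$ by $M$ tame steps.

Project $W$, extend it by $Ce$ at both ends, and restrict it to the frozen mouth. The extension is possible because of the room left in Lemma \ref{curves}. Lemma \ref{shadow} maps our orbits injectively to frozen orbits from this curve, and distorts mass by a factor $1+O(V^{-1/3})$. Since $e=o(r_*)$, the frozen orbits end where $g^+(\cdot,\cdot,t_W,v_W)=1$. By Lemma \ref{mix} their relative mass is at most $(1+O(\eta))p^+(t_W,v_W)+V^{-9}$. The extensions add a total mass $O(eV)$, which is negligible by \eqref{ppm}. Summing over $W$ gives the upper bound.

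For the lower bound, shorten the projections by $Ce$ instead, drop those shorter than $V^{-10}$, and apply Lemma \ref{mix} to $g^-$. By the frozen version of Lemma \ref{back}, we may keep only the frozen orbits with $M$ steps that are all $N_0/2$-tame. If such an orbit ends where $g^->0$, its shadow in the moving table is tame and ends in $\cT$. An orbit is captured at most once in a run, so these events are disjoint for different $j$. Curves on which the stopping rule has been triggered contribute at most $MV^{-1+}$. This proves \eqref{sandwich}.

\emph{Step 3: the flux.} Apply Lemma \ref{avg} to $\tau$, with $\omega$ proportional to $p^\pm/\langle\tau\rangle$. With an expected error $V^{-0.01+}$, the sums in \eqref{sandwich} become
\[
\sum\frac{v_j\,p^\pm(t_j,v_j)}{\langle\tau\rangle(t_j)}\,(t_{j+1}-t_j).
\]
The coefficient has Lipschitz constant $V^{0.7+}$ in $t$ and $V^{0.2+}$ in $\log v$. By Lemma \ref{loss} we may replace the sum by an integral, and hold $v$ constant on time windows of length $V^{-1/2}$. The expected error is $V^{-0.3+}$. By \eqref{ppm}, it remains to compute on each window
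\begin{equation}\label{fluxint}
\int\frac{v}{\Omega(t)}\operatorname{area}\{(\theta,L):(\theta,L,t,v)\in\cT\}\,dt .
\end{equation}

Fix $L$ and $v$, and a time $s$ with $w(s)=|L|$ and $\dot w(s)<0$. The map $R$ is a translation of the cylinder $(\theta,t)$, with fundamental domain of area $2\pi\sqrt{1-L^2}/v$. By Lemma \ref{edge}(ii), an $R$-orbit has at most one point of $\cT$ near time $s$, namely its last visit to $\cM$ before the mouth closes.

Suppose that $|L|$ is at distance at least $V^{-10\delta}$ from the critical values and that $\|i\alpha(L)\|\ge V^{-\delta}/i$ for $i\le V$. This excludes a set of $L$ of length $O(V^{-\delta}\log V)$. The number of chords with $b_0^2/4<w-|L|<b_0^2/2$ is at least of order $Vb_0^2$, so their angles are $O(V^{-2\delta}b_0)$-dense. Hence one of them is in $\cM$, and the last visit lies in $\cE$. So for these $L$ every $R$-orbit has exactly one point of $\cT$ near time $s$.

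Integrate over both signs of $L$. The integral \eqref{fluxint} becomes
\[
\int\frac{4\pi\sqrt{1-w^2}\,\max(-\dot w,0)}{\Omega}\,dt=\int\lambda\,dt .
\]
The excluded $L$ give a total error $O(V^{-\delta}\log V)$, and the ends of the windows give $V^{-1/6+}$. By Lemma \ref{loss} and \eqref{adiabatic}, the run lasts until $\min(u,\zeta)$ with probability $1-O(V^{-\delta})$. Therefore
\[
\PP(\zeta\le u)=\int_{t_{W_0}}^u\lambda(t)\,\PP(\zeta>t)\,dt+O(V^{-\delta/2}),
\]
and Gronwall's inequality completes the proof.
\end{proof}

\subsection{Release}
\begin{lemma}\label{release}
Apart from mass $O(V^{-\delta})$, the captured orbits form a family of admissible curves after their next two passages through the stem. These occur within time $V^{-1/2}$ of $\hat\zeta$, and change the speed by $O(1)$.
\end{lemma}
\begin{proof}
By Corollary \ref{runK}, the curves of $\cG_*$ that meet $\cE$ have flux $V^{2/3+}$. On one of them the captured points form $V^{0+}$ intervals, in a range of $|L|$ of length $Cb_0^2$. By Lemma \ref{edge}(ii), their return times are at least $V^{1-}$ and take $V^{1/3+}$ values. For each $n$ there are $V^{1/3+}$ values of $m$. By Lemma \ref{zeros}, the captured set splits into $V^{2/3+}$ intervals of constant symbol. So the resulting incoming curves have total flux $V^{2/3+}V^{2/3}V^{-1}=V^{1/3+}$.

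They lie in $w-|L|\le V^{-2/3+}$, $|\theta|\le V^{-1/3+}$. Grazing removes mass $V^{1/3+}\epsilon$. After the stem $w-|L|\le V^{-1/3+}$, so Lemma \ref{wild}(ii) applies. The next step is therefore tame outside mass $V^{1/3-11/30+}=V^{-1/30+}$. It enters the stem with $|\theta|\le V^{-1/6+}$, so $|k|\le1$. By Lemma \ref{pieces}, the image curves that contain tame orbits have flux $V^{1/6+}$. Those that are not admissible have mass $V^{1/6-0.17+}$.
\end{proof}

\section{Exponential Acceleration}\label{ScExp}
We first verify \eqref{rate}, following the computation in \cite{GRT}. The map $s\mapsto\hat s$ is a bijection from $\{\dot w<0\}$ to $\{\dot w>0\}$ in $[0,1]$, up to finite sets. In the model the particle is almost surely free at time $s$ if and only if it is free at time $\hat s$. So $\mathsf p(\hat s)=\mathsf p(s)$. Also $\Omega_c(\hat s)=\Omega_c(s)$, and $\dot{\mathsf p}=-\lambda\mathsf p$ where $\dot w<0$. Integration by parts gives
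\[
\EE\xi=-\int_0^1\mathsf p\,\frac{d\Omega_s}\Omega=\int_0^1\log\Omega\,d\mathsf p+\int_0^1\mathsf p\,\frac{d\Omega_c}\Omega .
\]
Pairing $s$ with $\hat s$ yields \eqref{rate}. The integrand there is nonnegative, and it is positive where $h(\hat s)\ne h(s)$. Since $\hat s$ is right-continuous, $\gamma>0$.

\begin{prop}\label{period}
There is $\delta_1>0$ with the following property. Let $W$ be admissible, of unit mass, with $V=v_W$ large and $|t_W|\le V^{-0.03}$. Apart from mass $V^{-\delta_1}$, it splits into intervals that are carried to admissible curves $W'$ with $|t_{W'}-1|\le v_{W'}^{-0.03}$. The variable $2\log(v_{W'}/v_W)$ can be coupled with $\xi$ so that they differ by at most $V^{-\delta_1}$ with probability at least $1-V^{-\delta_1}$.
\end{prop}
\begin{proof}
Start a run from $W$. After each capture, start new runs from the curves of Lemma \ref{release}. Successive captures occur in different intervals of decrease of $w$, so an orbit takes part in $O(1)$ runs before time $1$. No capture or release occurs within $O(V^{-0.03})$ of time $1$, since $w(1)$ is a critical value.

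Stop at the first admissible curve with $t_{W'}\ge1$. In a run, the expected number of steps that start on non-admissible curves is $O(V^{0.83})$. By \eqref{CS} their expected total duration is at most $V^{-0.085+}$. So we stop in time, apart from mass $O(V^{-\delta})$.

By Proposition \ref{poisson}, the capture time in each run can be coupled with that of the model started at the same time. The error and the failure probability are negative powers of $V$. The rate $\lambda$ is bounded, and $s\mapsto\hat s$ is $\frac12$-H\"older between finitely many discontinuities. So these couplings can be made successively, and all capture and release times agree with those of the model up to a negative power of $V$. The energy obeys \eqref{adiabatic} during a run and is constant during capture.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Condition on $\theta$. If $\cos\theta\ge V^{-0.04}$, the initial states form an admissible curve with constant density, on which $t=t_0-L\tan\theta/V$. The other angles have probability $O(V^{-0.08})$.

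Apply Proposition \ref{period} in each period, to each curve produced in the previous one. Conditionally on the earlier curves, the state is distributed according to the normalized measure of the current curve. We obtain admissible curves $W^{(n)}$, with speeds $V_n$, and variables $\xi_n$. We use fresh randomness in each coupling, and sample $\xi_n$ independently after a failure. Given the past, $\xi_n$ has the law of $\xi$. So the $\xi_n$ are independent.

Let $S_n=\xi_1+\dots+\xi_n$. Since $\xi$ is bounded and $\gamma>0$, there is $\delta_2>0$ with $\EE\exp(-\delta_2(\xi-\gamma/2))\le1$. By the maximal inequality,
\[
\PP\big(S_n\ge\gamma n/2-\log V\text{ for all }n\big)\ge1-V^{-\delta_2}.
\]
Suppose this lower bound holds up to time $n$ and the first $n$ couplings succeed. By induction,
\[
|2\log(V_n/V)-S_n|\le\sum_{i<n}V_i^{-\delta_1}=O(V^{-\delta_1/2}),\qquad V_n\ge\tfrac12V^{1/2}\exp(\gamma n/4).
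\]
The conditional probability that the next coupling fails is at most $V_n^{-\delta_1}$. These bounds add up to $O(V^{-\delta_1/2})$.

If no coupling fails, the orbit is defined for all time. By Lemma \ref{stem} and its proof, $\log E$ changes by $O(|t-t'|+v^{-0.49})$ between times $t$ and $t'$. Hence $\log E(n)=\log(V_n^2/2)+O(V_n^{-0.03})$, which gives the stated approximation. Also $\log E$ varies by $O(1)$ within a period, so the strong law of large numbers gives \eqref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
In the table frozen at time $0$, almost every state outside the permanent island eventually leaves the stem through the mouth without meeting a corner. Indeed, in the cap $\alpha/\pi$ is almost surely irrational. After rescaling time by $V$, the orbits of the moving table converge to these frozen orbits on bounded intervals.

So, given $\varepsilon>0$, there is $P$ with the following property for large $V$. All but a proportion $\varepsilon$ of our initial conditions leave the stem before time $P/V$, with speed in $[V/2,3V]$. The flow preserves Liouville measure, whose flux through the mouth is $v^2\cos\theta\,dx\,d\theta\,dt\,dv$. By Theorem \ref{thm2}, those among them that violate \eqref{growth} have measure $O(PV^{2-\delta_*})$. The total measure is a constant multiple of $V^2$, and $\varepsilon$ is arbitrary.
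\end{proof}

\section{Conclusion}\label{ScFinal}
We have shown that the exchange between a chaotic sea and an elliptic island accelerates most high-energy orbits exponentially, for all time, in a deterministic billiard with smoothly moving walls. Each period restores a long unstable curve, up to an error that is a negative power of the speed. The acceleration makes these errors summable, and this is why the random walk of \cite{GRT} remains accurate forever.

Parts of the conjecture remain open. The long stem is needed in the growth lemma and in the coupling argument; a short stem would require control of repeated passages near the corners of the mouth. We have not treated tilted stems or a cap of varying radius, which \cite{GRT} also allows. Finally, our exceptional set has vanishing relative measure at high energy. We do not know whether its measure outside the permanent island is finite, as it is for the trapping billiards of \cite{Zhou}.

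\end{document}
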